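\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}^{\circ}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wh}{\widehat}

\title[Measure Rigidity with Fuchsian Ends]{Measure Rigidity in Hyperbolic Manifolds with Fuchsian Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a geometrically finite hyperbolic manifold with Fuchsian ends, possibly with cusps. For every $k\geq 3$, we prove the analogue of Ratner's measure classification theorem for the action of $\SO(k,1)$ on the frame bundle of $M$. We deduce an equidistribution theorem for closed geodesic submanifolds. We also show that the closure of a geodesic $k$-plane meeting the interior of the convex core is a properly immersed geodesic submanifold, which Lee and Oh had proved in the absence of cusps. The results apply to all Kleinian sphere packings of dimension at least $3$, including the Soddy packing. The proofs replace recurrence in infinite volume by the action of two lattices on the boundary of the core.
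\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of Results}

Let $M$ be a complete hyperbolic manifold of dimension $d$. The group $H=\SO(k,1)$ acts on the frame bundle of $M$, and its orbits project to the immersed geodesic $k$-planes. For $M$ of finite volume, Ratner classified the invariant measures~\cite{RatnerMeasure}, the orbit closures were found in~\cite{RatnerTop,Shah}, and Mozes and Shah described the limits of sequences of closed orbits~\cite{MozesShah}.

In infinite volume, progress has been mainly topological. McMullen, Mohammadi and Oh classified the closures of geodesic planes in convex cocompact $3$-manifolds with Fuchsian ends~\cite{MMO}; see~\cite{MMO2,BenoistOh} for acylindrical manifolds and~\cite{Oh} for a survey. Lee and Oh treated convex cocompact manifolds with Fuchsian ends in all dimensions~\cite{LeeOh}. These proofs rest on a thick recurrence property of unipotent orbits. Khalil showed that this property fails generically when a $3$-manifold has a rank-$1$ cusp~\cite[Theorem 1.1]{Khalil}. Invariant measures have been classified for full horospherical subgroups~\cite{Burger,Roblin,Winter}. To our knowledge, the measure classification problem for $H$ in the setting of Lee and Oh has remained open.

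We solve this problem for all $k\geq 3$, and we allow cusps (Theorem~\ref{thm: measures}). We then prove the analogue of the theorem of Mozes and Shah (Theorem~\ref{thm: equidistribution}) and extend the classification of $H$-orbit closures to manifolds with cusps (Theorem~\ref{thm: closures}). In particular, all three questions are answered for geodesic hypersurfaces in every dimension $d\geq4$. We do not treat $k=2$, nor the actions of unipotent subgroups.

\subsection{Preliminary Notions}

Fix $3\leq k<d$. Let $G=\SO(d,1)$ act on the hyperboloid $\H^d\subset\R^{d,1}$, and let $\G<G$ be discrete and torsion-free. Write $M=\G\backslash\H^d$, and let $C\subset\H^d$ be the convex hull of the limit set. We say that $M$ has \textbf{Fuchsian ends} if the convex core $\G\backslash C$ has finite positive volume and non-empty totally geodesic boundary. This is assumed throughout.

The domain of discontinuity is then a union of disjoint round balls, which may touch. Such configurations are the Kleinian sphere packings of~\cite{KapovichKontorovich}. The Soddy packing, generated by five mutually tangent balls in $\mathbb{S}^3$, is an example with $d=4$.

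A \textbf{plane} is a complete totally geodesic subspace $P\subset\H^d$, of any dimension. We write $V_P\subset\R^{d,1}$ for its linear span, $\G_P$ for its stabilizer in $\G$, and $H_P\cong\SO(\dim P,1)$ for the subgroup of $G$ fixing $V_P^\perp$ pointwise. Fix a $k$-plane $P_0$ and put $H=H_{P_0}$. Inside the frame bundle $\G\backslash G$, consider the open $H$-invariant set
\[ F^*=\{\G g:\ gP_0 \text{ meets the interior of } C\}. \]

A plane $Q$ is \textbf{closed} if its $\G$-translates form a locally finite family, that is, if $\G_Q\backslash Q\to M$ is proper. We allow $Q=\H^d$. For such $Q$, the group
\[ L_Q=\overline{\G_Q H_Q} \]
is a compact extension of $H_Q$. If $gP_0\subset Q$, then $\G\backslash\G L_Q g$ is a closed orbit of the group $g^{-1}L_Qg$, which contains $H$. We denote by $m_{Q,g}$ the restriction to $F^*$ of the Haar measure of this orbit. For $Q=\H^d$ we simply write $m$.

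\subsection{Invariant Measures}

Our main result says that these are the only examples.

\begin{theorem}\label{thm: measures}
The ergodic $H$-invariant Radon measures on $\G\backslash G$ which are concentrated on $F^*$ are exactly the multiples of the measures $m_{Q,g}$, where $Q$ is a closed plane meeting the interior of $C$ and $gP_0\subset Q$.
\end{theorem}

For $k=d-1$, an ergodic measure on $F^*$ is therefore either carried by one closed $H$-orbit or proportional to $m$.

\begin{remark}
Outside $F^*$ the problem belongs to the finite volume theory. A plane missing the interior of $C$ lies in a closed half-space cut off by one component $W$ of $\partial C$, so only the lattice $\G_W<H_W$ is involved. The stabilizer of the plane in $H_W$ is a compact extension of a trivial, unipotent or simple group, and Ratner's theorem applies directly.
\end{remark}

\subsection{Equidistribution of Closed Immersions}

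In the convex cocompact case, Lee and Oh proved a topological form of the next statement~\cite{LeeOh}.

\begin{theorem}\label{thm: equidistribution}
Let $m_n=m_{Q_n,g_n}$ be measures as in Theorem~\ref{thm: measures}. Suppose that each closed plane $Q\neq\H^d$ contains a $\G$-translate of $Q_n$ for only finitely many $n$. Then there are constants $c_n>0$ such that
\[ c_n\int\varphi\,dm_n\longrightarrow\int\varphi\,dm\qquad\text{for all }\varphi\in C_c(F^*). \]
\end{theorem}

For instance, any infinite sequence of distinct properly immersed geodesic hypersurfaces meeting the interior of the core becomes equidistributed in that interior.

\begin{remark}
Theorem~\ref{thm: equidistribution} is false for $k=2$. In the Apollonian orbifold, Zhang found a sequence of closed planes which accumulates only on finitely many closed planes~\cite{Zhang}.
\end{remark}

\subsection{Closures of Immersions}

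For convex cocompact $\G$, the following result is due to Lee and Oh~\cite{LeeOh}, whose theorem also covers $k=2$.

\begin{theorem}\label{thm: closures}
Let $\G g\in F^*$ and $P=gP_0$. There is a closed plane $Q\supset P$ such that
\[ \overline{\G\backslash \G gH}\cap F^*=(\G\backslash\G L_Qg)\cap F^*. \]
The closure of the image of $P$ in $M$ is the image of $Q$.
\end{theorem}

This gives a statement of Oppenheim type for sphere packings.

\begin{corollary}\label{cor: angles}
Consider a Kleinian sphere packing of $\mathbb{S}^n$, $n\geq3$, and a round hypersphere $S$. The set of angles at which $S$ crosses the spheres of the packing is either finite or dense in $(0,\pi/2]$.
\end{corollary}

\subsection{Boundary Lattices in Place of Recurrence}

Our starting point is Khalil's recurrence-free density criterion~\cite[Theorem 1.3 and Lemma 5.1]{Khalil}, which develops a technique from~\cite{MMO}. There, a circle crossing a disk of the packing is regarded as a curve of constant curvature in the hyperbolic metric of the disk. The lattice stabilizing the disk preserves the curvature, while it moves the geodesic with the same endpoints into a compact set. In other words, a plane crossing a component $W$ of $\partial C$ is recorded by an angle, which $\G_W$ preserves, and a trace on $W$, which lives in finite volume.

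For $k=2$ the trace is a geodesic and has no rigidity. For $k\geq 3$ it is subject to Ratner's theorems, so $\G_W$ controls everything except the angle. We remove this last invariant with a second component $W'$: the angles with $W$ and $W'$ can be prescribed independently. Planes crossing more than one boundary component are also singled out in Miller's work on arithmeticity~\cite{Miller}. Khalil's argument enters a second time, in Proposition~\ref{prop: closed}, to deal with angles tending to $0$.

Section~\ref{sec: prelim} collects the finite volume results that we quote. Section~\ref{sec: two walls} contains the geometry of two boundary components, and Section~\ref{sec: closed} a criterion for a plane to be closed. The three theorems are proved in Sections~\ref{sec: measures}, \ref{sec: equidistribution} and~\ref{sec: closures}.

\section{Background and Preliminaries}\label{sec: prelim}

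\subsection{Walls and the Double}

The components of $\partial C$ are called \textbf{walls}. They form a locally finite family of disjoint hyperplanes. For a wall $W$, let $b_W$ be the unit vector orthogonal to $V_W$ with $\ip{\cdot}{b_W}\geq0$ on $C$. This inequality defines the \textbf{core side} of $W$. The group $\G_W$ fixes $b_W$, so $\G_W<H_W$.

The double of the core along its boundary is a complete manifold $\G'\backslash\H^d$ of finite volume, with $\G<\G'<G$. The core is a closed subset of the double. Hence the sets $\g C$, $\g\in\G'/\G$, are disjoint and locally finite. No geodesic stays inside a cusp neighborhood of the double, so there is a compact set $K_1\subset C$ such that
\begin{equation}\label{eq: thick}
\text{every complete geodesic in $C$ meets }\G K_1.
\end{equation}

A plane $P$ \textbf{crosses} $W$ if it meets $W$ and is not contained in it. Its \textbf{trace} $P\cap W$ then has codimension one in $P$. A \textbf{crossing plane} is one which crosses some wall. A plane which meets $C$ is crossing, or lies in a wall, or lies in the interior of $C$. We write $P\vee Q$ for the smallest plane containing $P$ and $Q$. A plane crossing two walls is spanned by its two traces, since these are disjoint.

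\subsection{The Space of Framed Planes}

Let $\PP_j$ be the space of $j$-planes. For compact $K\subset\H^d$, the set $\PP_j(K)$ of those which meet $K$ is compact.

We use Witt's theorem in the following form. Let $Q$ be a plane. If two tuples in $V_Q$ have the same positive definite Gram matrix, and their orthogonal complements in $V_Q$ have dimension at least $2$, then they differ by an element of $H_Q$. One can stay in the identity component because the isometry group of the complement meets all four components of $\mathrm{O}(V_Q)$.

Thus $X=G/H$ is the space of orthonormal tuples $x=(x_1,\dots,x_{d-k})$ of spacelike vectors. The orthogonal complement of $x$ determines a $k$-plane $P_x$. The map $x\mapsto P_x$ is proper, and the stabilizer of $x$ is $H_{P_x}$. Since $H$ is unimodular, $H$-invariant Radon measures on $\G\backslash G$ correspond to $\G$-invariant Radon measures on $X$, and ergodicity is preserved. We work in $X$ from now on. It contains the open sets
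\[ X_W=\{x: P_x\text{ crosses }W\},\qquad X^\times=\bigcup_W X_W,\qquad X^*=\{x:P_x\cap\operatorname{int}C\neq\emptyset\}. \]

The \textbf{angle map} of a wall $W$ is
\[ a_W(x)=\big(\ip{x_i}{b_W}\big)_i\in\R^{d-k}. \]
We have $x\in X_W$ if and only if $|a_W(x)|<1$, and then $|a_W(x)|$ is the cosine of the angle between $P_x$ and $W$. Witt's theorem, applied to the projections of the $x_i$ to $V_W$, shows that the fibers of $a_W$ in $X_W$ are the $H_W$-orbits. The stabilizer of $x\in X_W$ in $H_W$ is $H_{P_x\cap W}$.

\subsection{Results in Finite Volume}

We quote the following facts.

\begin{theorem}\label{thm: finite volume}
Let $\Delta$ be a lattice in a connected linear Lie group $G_1$. Let $S<G_1$ be a connected non-compact simple subgroup and $U=\{u_t\}<G_1$ a unipotent one-parameter subgroup.
\begin{enumerate}
\item \cite{RatnerTop,RatnerMeasure} We have $\overline{\Delta S}=\Delta L$ for a closed connected group $L\supset S$ in which $\Delta\cap L$ is a lattice. The same holds for $U$. Each $U$-orbit is equidistributed in its closure, and only countably many groups $L$ arise as $U$ varies.
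\item \cite{Dani,RatnerMeasure} Every ergodic $S$-invariant Radon measure on $\Delta\backslash G_1$ is finite, and is the Haar measure of a closed orbit of a connected group containing $S$.
\item \cite[Theorem 2]{DaniMargulis} If $yU$ is equidistributed in $\Delta\backslash G_1$, $y_n\to y$ and $t_n\to\infty$, then the segments $\{y_nu_t:0\leq t\leq t_n\}$ become equidistributed.
\item \cite[Theorem 6.1]{DaniMargulis} For every compact $D\subset\Delta\backslash G_1$ there is a compact set in which every segment of a $U$-orbit meeting $D$ spends at least half of its time.
\end{enumerate}
\end{theorem}

In (2), Dani's theorem covers the space by countably many sets of finite measure invariant under a unipotent subgroup of $S$, and these are $S$-invariant by the Mautner phenomenon.

\begin{definition}
A plane $N\subset C$ of dimension at least $2$ is \textbf{periodic} if $\G_N\backslash N$ has finite volume.
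\end{definition}

Periodic planes are properly immersed in the double, and so are closed. There are countably many of them, because $N$ is determined by the finitely generated group $\G_N$. Walls are properly embedded in the double, so they are periodic by (2).

\begin{lemma}\label{lem: hull}
Let $T\subset C$ be a plane of dimension at least $2$. There is a smallest periodic plane $\wh T$ containing $T$. Moreover, $\overline{\G H_T}=\G L$, where $L$ is a closed connected group preserving $\wh T$ and containing $H_{\wh T}$, and $\G\cap L=\G'\cap L$ is a lattice in $L$.
\end{lemma}

\begin{proof}
Write $\overline{\G'H_T}=\G'L$ as in (1). A connected subgroup of $G$ containing $H_T$ is the product of some $H_N$, with $N\supset T$, and a group fixing $N$ pointwise; see~\cite{ChenGreenberg}. Then $N\subset\overline{\G'T}\subset\G'C$, so $N\subset C$ by connectedness. An element of $\G'$ preserving $N$ must preserve $C$. Hence $\G'\cap L\subset\G$, the plane $N$ is periodic, and $\overline{\G H_T}=\G L$. If $N'\supset T$ is periodic, then $LN'$ is a connected family of planes inside $\overline{\G H_T}N'=\G N'$. So $L$ preserves $N'$, and $N\subset N'$.
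\end{proof}

If $T$ lies in a wall $W$, then so does $\wh T$, and $\G_{\wh T}\subset\G_W$. Traces of $k$-planes have dimension $k-1\geq2$, so the lemma gives
\begin{equation}\label{eq: one wall}
H_{\wh T}\,x\subset\overline{\G x}\qquad\text{for }x\in X_W,\quad T=P_x\cap W.
\end{equation}

We will often use that a proper real analytic subset of a connected Lie group is Haar null.

\begin{lemma}\label{lem: generic}
Let $T$ be any plane of dimension at least $2$, and $U_0<H_T$ a unipotent one-parameter subgroup. For almost every $h\in H_T$, the group $U=hU_0h^{-1}$ satisfies $\overline{\G'U}=\overline{\G'H_T}$.
\end{lemma}

\begin{proof}
We have $\overline{\G'U}=\G'L$ with $L$ in a countable family. If one such $L$ contains $hU_0h^{-1}$ for a set of $h$ of positive measure, it does so for all $h$, and then $L\supset H_T$.
\end{proof}

\section{Planes Crossing Two Walls}\label{sec: two walls}

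We first check that a second wall is always available. Compare~\cite[Lemma 2.4]{Miller}. A \textbf{half-plane} of $P$ is a half-space of the hyperbolic space $P$.

\begin{lemma}\label{lem: two}
A crossing plane of dimension at least $2$ crosses at least two walls.
\end{lemma}

\begin{proof}
If $P$ crosses exactly one wall, then a half-plane $P^+$ lies in $C$. By Lemma~\ref{lem: generic}, there is a unipotent one-parameter group $U<H_P$ with $H_P\subset\overline{\G'U}$ whose fixed point is interior to the ideal boundary of $P^+$. Some horocycle $Up$ lies in $P^+$. Then $P=H_Pp\subset\overline{\G'Up}\subset\G'C$. By connectedness $P\subset C$, a contradiction.
\end{proof}

\begin{lemma}\label{lem: countable}
All traces of a closed plane of dimension at least $3$ are periodic. In particular, there are only countably many closed crossing planes of dimension at least $3$.
\end{lemma}

\begin{proof}
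Let $Q$ be closed and let $T=Q\cap W$ be a trace. By Lemma~\ref{lem: hull}, the connected family $H_{\wh T}Q$ lies in the discrete set $\G Q$. So $H_{\wh T}$ preserves $Q$ and $W$, which forces $\wh T=T$. By Lemma~\ref{lem: two}, $Q$ is spanned by two periodic planes.
\end{proof}

The next two lemmas describe what happens at one wall when a plane is moved along another. The first concerns traces and the second concerns angles.

\begin{lemma}\label{lem: sweep}
Let $P$ be a $k$-plane crossing $W$. Let $R$ be a plane with $P\cap W\subset R\subset W$, and put $Q=R\vee P$. Let $R'$ be a plane in a wall $W'\neq W$. Suppose that, for a set of $h\in H_R$ of positive measure, $hP$ crosses $W'$ and $hP\cap W'\subset R'$. Then $Q\cap W'\subset R'$.
\end{lemma}

\begin{proof}
The condition $\dim(hV_P\cap V_{R'})\geq k$ is analytic, so it holds for all $h\in H_R$. The plane $R=Q\cap W$ has codimension one in $Q$, and the $H_R$-orbits in $Q$ are the level sets of the signed distance to $R$. Since $P$ crosses $W$, it meets all of them. Thus any $q\in Q\cap W'$ lies on some $hP$. This plane meets $W$, so it is not contained in $W'$. Hence $hV_P\cap V_{W'}$ has dimension $k$ and equals $hV_P\cap V_{R'}$. It follows that $q\in R'$.
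\end{proof}

For a plane $Q$, put $X^Q=\{x\in X:P_x\subset Q\}$. An $H_Q$-orbit in $X^Q$ will be called a \textbf{leaf} over $Q$. If $\dim Q=k$, a leaf is a single point.

\begin{lemma}\label{lem: angles}
Let $Y$ be a leaf over a plane $Q$ crossing two distinct walls $W$ and $W'$. Then every $H_{Q\cap W}$-orbit in $Y\cap X_W$ meets every $H_{Q\cap W'}$-orbit in $Y\cap X_{W'}$. Moreover, $Y\cap X^\times$ is connected.
\end{lemma}

\begin{proof}
Let $r=\dim Q-k$. After one fixed orthogonal change of the tuples, we may assume that the first $r$ vectors of each $x\in Y$ lie in $V_Q$ and the others lie in $V_Q^\perp$. So $Y$ is the space of orthonormal spacelike $r$-tuples in $V_Q$. Let $b,b'\in V_Q$ be unit normals to $Q\cap W$ and $Q\cap W'$. They are linearly independent. As in \S\ref{sec: prelim}, the $H_{Q\cap W}$-orbits in $Y\cap X_W$ are the fibers of the map $x\mapsto(\ip{x_i}{b})_{i\leq r}$ over the open unit ball of $\R^r$, and likewise for $W'$.

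Let $a,a'$ lie in this ball. Choose linearly independent $v,v'\in\R^{k,1}$ with
\[ \ip vv=1-|a|^2,\qquad \ip{v'}{v'}=1-|a'|^2,\qquad \ip v{v'}=\ip b{b'}-a\cdot a'. \]
This is possible because the Lorentz form takes every real value on the non-zero vectors of $v^\perp$. By Witt's extension theorem, some isometry $\R^r\oplus\R^{k,1}\to V_Q$ sends $(a,v)$ to $b$ and $(a',v')$ to $b'$. The image of the standard basis of $\R^r$ lies in both prescribed fibers.

Each set $Y\cap X_W$ fibers over a ball with connected fibers, and any two of these sets meet. This gives the last assertion.
\end{proof}

\section{A Criterion for Closedness}\label{sec: closed}

The walls only detect accumulation on crossing planes. Here we show that no other accumulation has to be checked.

Let $T\subset C$ be a plane of dimension at least $2$ and put $N=\wh T$. For a small linear map $A:V_T\to V_N^\perp$, let $T[A]$ be the plane whose span is the graph of $A$. For $h\in H_T$, the graph of $A$ is the image under $h$ of the graph of $Ah$. By projecting orthogonally to $V_N$, any sequence of planes converging to $T$ can be written, for large $n$, as
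\begin{equation}\label{eq: graph}
T_n=l_nT[A_n],\qquad l_n\in H_N,\quad l_n\to e,\quad A_n\to0.
\end{equation}
The next lemma is a form of the polynomial divergence argument of Margulis, used in this way in~\cite{Shah,MMO}.

\begin{lemma}\label{lem: drift}
In~\eqref{eq: graph}, suppose that $T_n\not\subset N$ for all $n$. Let $T^+$ be a half-plane of $T$. There is a horocycle $Up\subset T^+$, with $U<H_T$, such that for every small $\e>0$ some $A$ of norm $\e$ has the following properties.
\begin{enumerate}
\item For every $l\in H_N$ there are $n_j\to\infty$, $h_j\in U$ and $\g_j\in\G_N$ with
\[ \g_jl_{n_j}h_j\to l\qquad\text{and}\qquad A_{n_j}h_j\to A. \]
In particular, $\g_jT_{n_j}\to lT[A]$.
\item A plane which contains $lT[A]$ for a set of $l\in H_N$ of positive measure has dimension greater than $\dim N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be as in Lemma~\ref{lem: hull}. By Lemma~\ref{lem: generic}, we can choose $U=\{u_t\}$ so that its orbit through the identity coset is equidistributed in $(\G\cap L)\backslash L$. Since $A_n\neq0$, we can also require that the null vector $\xi$ fixed by $U$ satisfies $A_n\xi\neq0$ for all $n$, and that it represents an interior point of the ideal boundary of $T^+$. Choose $p$ with $Up\subset T^+$.

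The map $t\mapsto A_nu_t$ is a polynomial of degree $2$, whose leading coefficient is a non-zero multiple of $\ip{\cdot}{\xi}A_n\xi$. Let $t_n$ be the first positive time at which $\|A_nu_t\|=\e$. Then $t_n\to\infty$. Along a subsequence, the polynomials $s\mapsto A_nu_{st_n}$ converge uniformly on $[0,1]$. Let $A$ be the value of the limit at $1$. By Theorem~\ref{thm: finite volume}(3), for each $\eta\in(0,1)$ the segments
\[ \{l_nu_t:\ (1-\eta)t_n\leq t\leq t_n\} \]
become equidistributed in $(\G\cap L)\backslash L$. Letting $\eta\to0$ slowly gives (1).

A plane $N'$ as in (2) contains $lT[A]$ for every $l\in H_N$, by analyticity. So $V_{N'}$ contains $lv+Av$ for all $l\in H_N$ and $v\in V_T$. The differences $lv-v$ span $V_N$, which is irreducible under $H_N$. Thus $V_{N'}$ contains both $V_N$ and the image of $A$.
\end{proof}

The following isolation statement plays the role of~\cite[Theorem 5.1]{MMO}. Its first step is the argument of~\cite[Lemma 5.1]{Khalil}.

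\begin{proposition}\label{prop: closed}
Let $Q$ be a crossing plane of dimension at least $3$. If no sequence of distinct $\G$-translates of $Q$ converges to a crossing plane, then $Q$ is closed.
\end{proposition}

\begin{proof}
Call $P$ an \emph{inner limit} if it is a limit of planes $P_n\in\G Q$ which all meet one compact subset of $C$. An inner limit meets $C$. By hypothesis, it either belongs to $\G Q$ or is contained in $C$.

\subsubsection*{\textbf{Step 1}} If $Q$ is not closed, then some inner limit is contained in $C$.

Let distinct planes $P_n\in\G Q$ converge to $P$. Then $P$ is not crossing. If it lies in the interior of $C$, we are done. Otherwise it lies in the closed half-space beyond some wall $W$.

Suppose that infinitely many $P_n$ do not cross $W$. They lie on its core side, so $P\subset W$. Points on the core side close to a given point of $W$ belong to $C$, so $P$ is an inner limit.

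Suppose instead that all but finitely many $P_n$ cross $W$. The crossing angles tend to $0$, since $P$ does not cross $W$. By~\eqref{eq: thick}, there are $\g_n\in\G$ such that $\g_n(P_n\cap W)$ meets $K_1$. Along a subsequence, $\g_nW$ is a fixed wall and $\g_nP_n$ converges. The angles are unchanged, so the limit is contained in that wall. It is an inner limit.

\subsubsection*{\textbf{Step 2}} No inner limit is contained in $C$.

Suppose otherwise, and choose such a limit $P=\lim P_n$ for which $N=\wh P$ has the largest dimension. Write $P_n=l_nP[A_n]$ as in~\eqref{eq: graph}. We have $P_n\not\subset N$, because $P_n$ is crossing.

We choose a half-plane $P^+$ of $P$. If $N$ lies in the interior of $C$, any choice will do. If $N$ lies in a wall $W$, consider the functionals $f_n=\ip{A_n\,\cdot}{b_W}$ on $V_P$. They are non-zero, as $P_n\not\subset W$, and $f_n(p_n)\geq0$ for a bounded sequence $p_n\in P$. A limit of $f_n/\|f_n\|$ is then positive on some future null vector. After passing to a subsequence, all the $f_n$ are positive on one half-plane $P^+$.

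Apply Lemma~\ref{lem: drift} with $\e$ small, and take $l\in H_N$ close to $e$. The vector
\[ q_j=\g_jl_{n_j}h_j\,(p+A_{n_j}h_jp) \]
represents a point of $\g_jP_{n_j}$. These points converge to a point close to $p$. If $N$ is interior to $C$, they eventually lie in $C$. If $N\subset W$, the same is true, because $\G_N$ and $H_N$ fix $b_W$ and so
\[ \ip{q_j}{b_W}=f_{n_j}(h_jp)>0. \]
Hence $lP[A]$ is an inner limit for all $l$ near $e$. Each of these planes belongs to $\G Q$ or lies in a periodic plane of dimension at most $\dim N$. In either case it lies in one of countably many planes of dimension at most $\dim N$. This contradicts Lemma~\ref{lem: drift}(2).
\end{proof}

\section{Classification of Invariant Measures}\label{sec: measures}

We now prove Theorem~\ref{thm: measures}, beginning with the invariance supplied by a single wall.

\subsection{Measures on Crossing Planes}

For a wall $W$ and a periodic plane $R\subset W$, let
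\[ X(W,R)=\{x\in X_W:\ \wh{P_x\cap W}=R\}. \]
These Borel sets form a countable partition of $X_W$.

\begin{lemma}\label{lem: one wall}
Let $\mu$ be a $\G_W$-invariant Radon measure on $X_W$. Its restriction to $X(W,R)$ is $H_R$-invariant.
\end{lemma}

\begin{proof}
By the ergodic decomposition, we may assume that $\mu$ is ergodic. It is then carried by one fiber of the invariant map $a_W$. That fiber is $H_W/H_T$, where $T$ is a $(k-1)$-plane in $W$. So $\mu$ corresponds to an ergodic $H_T$-invariant Radon measure on $\G_W\backslash H_W$.

Since $k-1\geq2$, Theorem~\ref{thm: finite volume}(2) applies. Together with Lemma~\ref{lem: hull}, it shows that $\mu$ is a sum of translates $\g_*\lambda$, with $\g\in\G_W$. Here $\lambda$ is the invariant measure on an orbit $Ly$, the group $L$ preserves a periodic plane $R_1\supset P_y\cap W$, and $L\supset H_{R_1}$. The traces of points of $Ly$ are distributed according to the invariant measure on the $(k-1)$-planes of $R_1$. Almost none of them lie in a smaller periodic plane, so $\lambda$ is concentrated on $X(W,R_1)$. The restriction of $\mu$ to $X(W,R)$ is therefore the sum of the terms with $\g R_1=R$. Each of these is $H_R$-invariant.
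\end{proof}

In the next proposition, local finiteness is required only on $X^\times$. This will matter in Section~\ref{sec: equidistribution}.

\begin{proposition}\label{prop: measures}
Let $\mu\neq0$ be an ergodic $\G$-invariant Radon measure on $X^\times$. There are a closed crossing plane $Q$ and an $L_Q$-invariant measure $\lambda$ on a single $L_Q$-orbit in $X^Q$ such that
\[ \mu=\sum_{\g\in\G/\G_Q}\g_*\big(\lambda|_{X^\times}\big). \]
\end{proposition}

\begin{proof}
For $x\in X_W$, put $Q_W(x)=\wh{P_x\cap W}\vee P_x$.

\subsubsection*{\textbf{Claim 1}} For almost every $x$, the plane $Q_W(x)$ does not depend on the wall $W$ crossed by $P_x$, and it belongs to a fixed countable family.

Fix walls $W\neq W'$ and periodic planes $R\subset W$, $R'\subset W'$. Let $E=X(W,R)\cap X(W',R')$. Let $E_0$ consist of those $x\in E$ for which $\{h\in H_R:hx\in E\}$ is Haar null. For every $y\in X$, the set $\{h\in H_R: hy\in E_0\}$ is null. By Lemma~\ref{lem: one wall} and Fubini's theorem, $\mu(E_0)=0$.

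Lemma~\ref{lem: sweep} now gives $Q_W(x)\cap W'\subset R'$ for almost every $x\in E$. The left side has the same dimension as $R$. If $\mu(E)>0$, we get $\dim R\leq\dim R'$, and equality follows by symmetry. Hence $Q_W(x)\cap W'=R'$ and
\[ Q_W(x)=R\vee R'=Q_{W'}(x) \]
for almost every $x\in E$. By Lemma~\ref{lem: two}, the countably many sets $E$ cover $X^\times$. This proves the claim.

Write $Q(x)$ for the common value. It is $\G$-equivariant. By ergodicity, there is a crossing plane $Q$ such that
\[ \mu=\sum_{\g\in\G/\G_Q}\g_*\mu_Q,\qquad\text{where }\mu_Q=\mu|_{\{Q(x)=Q\}}. \]

\subsubsection*{\textbf{Claim 2}} We have $\mu_Q=\lambda|_{X^\times}$, with $\lambda$ as in the statement.

Let $Q$ cross $W$ and put $R=Q\cap W$. On $X_W$, the measure $\mu_Q$ is the restriction of $\mu$ to $X(W,R)\cap X^Q$, or zero if $R$ is not periodic. By Lemma~\ref{lem: one wall}, it is $H_R$-invariant there.

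Now let $Q$ cross two distinct walls $W,W'$, with traces $R,R'$. On the open set $X_W\cap X_{W'}$, the distribution $\mu_Q$ is annihilated by the Lie algebras $\mathfrak h_R$ and $\mathfrak h_{R'}$, hence by the Lie algebra they generate. The quotient $\mathfrak h_Q/\mathfrak h_R\cong V_R$ is irreducible under $\mathfrak h_R$, so $\mathfrak h_R$ is a maximal subalgebra of $\mathfrak h_Q$. Since $R\neq R'$, the two algebras generate $\mathfrak h_Q$. By Lemma~\ref{lem: two}, $\mu_Q$ is annihilated by $\mathfrak h_Q$ on all of $X^\times$.

The leaves over $Q$ are the fibers of the map sending $x\in X^Q$ to the tuple of projections of the $x_i$ to $V_Q^\perp$. Its image is a compact Stiefel manifold $B$. Fix an invariant measure on the $k$-planes of $Q$, and let $\lambda_Y$ be the $H_Q$-invariant measure on the leaf $Y$ which projects to it. Disintegrate $\mu_Q$ over $B$. Almost every conditional measure is annihilated by $\mathfrak h_Q$, so it is locally a constant multiple of $\lambda_Y$ on $Y\cap X^\times$. This set is connected by Lemma~\ref{lem: angles}. Therefore
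\[ \mu_Q=\lambda|_{X^\times},\qquad \lambda=\int_B\lambda_Y\,d\sigma(Y), \]
for a measure $\sigma$ on $B$, which is finite because $\mu$ is Radon.

The measure $\sigma$ is invariant and ergodic under $\G_Q$, which acts through the compact group $\mathrm O(V_Q^\perp)$. So $\sigma$ is the Haar measure on one orbit of the closure of the image of $\G_Q$. This closure is the image of $L_Q=\overline{\G_QH_Q}$, and the claim follows.

\subsubsection*{\textbf{Claim 3}} The plane $Q$ is closed.

Suppose that distinct planes $\g_nQ$ converge to a crossing plane $Q_\infty$. Take a compact neighborhood $O$ of a crossing $k$-plane of $Q_\infty$, consisting of crossing planes. By Claim 2, the image of $(\g_n)_*\mu_Q$ in $\PP_k$ is the invariant measure on the $k$-planes of $\g_nQ$, with a normalization independent of $n$, restricted to the crossing ones. So it gives $O$ a mass bounded away from $0$ for large $n$. Summing over $n$ contradicts the local finiteness of $\mu$. Proposition~\ref{prop: closed} finishes the proof.
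\end{proof}

\subsection{Proof of Theorem~\ref{thm: measures}}

An ergodic measure concentrated on $X^*$ lives either on $X^\times$ or on the planes contained in $C$.

In the second case it is an $H$-invariant Radon measure on the frame bundle of the double. By Theorem~\ref{thm: finite volume}(2) and Lemma~\ref{lem: hull}, it is a multiple of $m_{Q,g}$ for a periodic plane $Q$.

In the first case we apply Proposition~\ref{prop: measures}. A $k$-plane of $Q$ contained in $C$ lies in a periodic plane, and no periodic plane contains the crossing plane $Q$. Hence
\begin{equation}\label{eq: null}
\text{$X^*\setminus X^\times$ is a null set in every leaf over a crossing plane.}
\end{equation}
So $\lambda|_{X^\times}=\lambda|_{X^*}$, and the measure is a multiple of some $m_{Q,g}$.

Conversely, $m_{Q,g}$ is ergodic for periodic $Q$ by the Mautner phenomenon. For crossing $Q$, consider the ergodic components of $m_{Q,g}$. By~\eqref{eq: null} and the above, they are multiples of measures $m_{Q',g'}$ supported on $\G L_Qg$, with $Q'$ closed and crossing. After a translation we have $Q'\subset Q$. There are countably many such $Q'$ by Lemma~\ref{lem: countable}, and the proper ones carry no mass. Thus $Q'=Q$ for almost every component. Almost every $k$-plane of $Q$ lies in no other translate of $Q$, so $g'\in L_Qg$. Hence $m_{Q,g}$ is ergodic. \qed

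\section{Equidistribution of Closed Orbits}\label{sec: equidistribution}

To deduce Theorem~\ref{thm: equidistribution}, we need a normalization which keeps the measures locally bounded, and an estimate which keeps them away from periodic planes.

\begin{lemma}\label{lem: cover}
There is a compact set $K_0\subset C$ such that, for every compact $K\subset C$, finitely many $\G$-translates of $\PP_k(K_0)$ cover $\PP_k(K)$.
\end{lemma}

\begin{proof}
Let $K_0$ be the closed $1$-neighborhood of $K_1$ in $C$. Suppose that $P_n\in\PP_k(K)$ misses the first $n$ translates of $K_0$, in some enumeration of $\G$. We may assume $P_n\to P$. By~\eqref{eq: thick}, it suffices to find a complete geodesic in $P$ whose points are limits of points of $P_n\cap C$, along a subsequence.

If $P$ crosses a wall, take a geodesic in the trace. If $P$ is interior to $C$, take any geodesic. If $P$ lies in a wall $W$, the part of $P_n$ on the core side of $W$ contains a half-plane whose boundary meets $K$. Take a geodesic in a limit of these half-planes.
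\end{proof}

The next lemma is a simple case of the linearization method of~\cite{DaniMargulis}. The additional point is that only planes meeting $C$ may appear on the right side.

\begin{lemma}\label{lem: linearization}
Let $N$ be a periodic plane, $2\leq j\leq\dim N$, and let $K\subset C$ be compact. There is a compact set $K'\subset C$ with the following property. For every $\eta>0$ there is an open set $O\subset\PP_j$, containing all $j$-planes of $N$, such that
\[ \nu\{T\in O\cap\PP_j(K):\ T\not\subset N\}\leq\eta\,\nu(\PP_j(K')) \]
for every $\G_N$-invariant Radon measure $\nu$ on $\PP_j$.
\end{lemma}

\begin{proof}
Fix a $j$-plane $T_0$, a point $o\in T_0$ and a unipotent one-parameter group $U=\{u_t\}<H_{T_0}$. Integrating Haar measure over the fibers of $g\mapsto gT_0$ turns $\nu$ into a $U$-invariant measure $\tilde\nu$ on $\G_N\backslash G$.

Let $\rho(g)$ be the Hilbert--Schmidt norm of the map $V_{T_0}\to V_N^\perp$ obtained by applying $g$ and projecting. Here $V_{T_0}$ carries the Euclidean norm determined by $o$. The function $\rho$ is left $\G_N$-invariant, it vanishes exactly when $gT_0\subset N$, and $\sinh d(go,N)\leq\rho(g)$. Also $\rho(gu_t)^2$ is a polynomial in $t$ of degree at most $4$. Call $g$ \emph{good} if this polynomial is non-constant and if, in case $N$ lies in a wall, the horocycle $gUo$ lies on the core side of that wall. The good set is invariant under $\G_N$ and $U$.

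Let $D=\{g:d(go,K)\leq1\}$. Apply Theorem~\ref{thm: finite volume}(4) in $\G'\backslash G$, and use that $N$ is properly immersed in the double. We get a compact set $D'\subset G$ such that any orbit segment which meets $\G_ND$, and on which $\rho\leq1$, spends half of its time in $\G_ND'$. Choose $\e_0\leq 1$ so small that $go\in C$ for all good $g\in D'$ with $\rho(g)<\e_0$. Put $K'=D'o\cap C$. For $\e<\e_0$, consider the following subsets of $\G_N\backslash G$:
\[ E_\e=\{g\in\G_ND\text{ good}:\rho(g)<\e\},\qquad E'=\{g\in\G_ND'\text{ good}:\rho(g)<\e_0\}. \]

Below, $c$ denotes constants independent of $\e$ and $\nu$. On a good orbit, each component of $\{\rho<\e_0\}$ is a bounded interval with $\rho=\e_0$ at its endpoints. By the Remez inequality, $\rho<\e$ on at most a fraction $c\,\e^{1/2}$ of it. If the component meets $E_\e$, then half of it lies in $E'$. The action of $U$ on the good set has a Borel cross-section, given by the first point at which $\rho$ is minimal. Integrating over orbits, we obtain
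\[ \tilde\nu(E_\e)\leq c\,\e^{1/2}\,\tilde\nu(E')\leq c\,\e^{1/2}\,\nu(\PP_j(K')). \]

Let $O$ consist of those $T$ such that $\rho(g)<\e$ for every $g\in D$ with $gT_0=T$. This set is open and contains the $j$-planes of $N$. Let $T\in O$ meet $K$ at a point $q$, with $T\not\subset N$. If $N$ lies in a wall, some half-plane of $T$ with $q$ on its boundary lies on the core side. In either case, the good $g\in D$ with $gT_0=T$ have Haar measure bounded below, uniformly in $T$. So the left side in the lemma is at most $c\,\tilde\nu(E_\e)$. It remains to take $\e$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: equidistribution}]
Regard $m_n$ as a measure on $X$, and let $\nu_n$ be its image in $\PP_k$. Rescale so that $\nu_n(\PP_k(K_0))=1$. By Lemma~\ref{lem: cover},
\begin{equation}\label{eq: bounded}
\sup_n\nu_n(\PP_k(K))<\infty\qquad\text{for every compact }K\subset C.
\end{equation}
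So the $m_n$ are locally bounded on $X^*$. Let $\mu$ be a vague limit of a subsequence, and let $\nu$ be its image. It suffices to show that $\mu$ is a positive multiple of $m$. By hypothesis, for each closed $Q\neq\H^d$, the $k$-planes of $Q$ form a $\nu_n$-null set for large $n$.

First, $\mu\neq0$. Apply Lemma~\ref{lem: linearization} with $K=K_0$ to each of the finitely many walls meeting $K_0$. By~\eqref{eq: bounded}, we can remove from $\PP_k(K_0)$ an open set containing the planes which lie in walls, at a cost of at most $1/2$ in $\nu_n$-measure. What remains is a compact set of planes meeting the interior of $C$.

Next, let $N$ be a periodic plane in the interior of $C$. Apply the lemma with $K$ a small ball around a point of $N$. The planes in $O$ which meet the interior of $K$ form an open set, whose $\nu_n$-measure is at most a constant times $\eta$ for large $n$. Thus the $k$-planes of $N$ are $\nu$-null. It follows that $\mu$ is concentrated on $X^\times$.

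Finally, let $Q\neq\H^d$ be a closed crossing plane. Fix a crossing $k$-plane $P\subset Q$ and two walls $W_1,W_2$ which it crosses. The traces $R_i=Q\cap W_i$ are periodic, by Lemma~\ref{lem: countable}. Choose a compact $K\subset C$ and an open neighborhood $O_1$ of $P$ whose members cross both walls, with both traces meeting $K$. A plane of $O_1$ which is not contained in $Q$ has, for some $i$, a trace on $W_i$ which is not contained in $R_i$.

Apply Lemma~\ref{lem: linearization} with $N=R_i$ and $j=k-1$ to the image of $\nu_n$ under the map taking a plane crossing $W_i$ to its trace. By~\eqref{eq: bounded}, for each $\eta>0$ we get an open neighborhood of $\{P'\in O_1:P'\subset Q\}$ whose $\nu_n$-measure is at most a constant times $\eta$ for large $n$. Hence the crossing $k$-planes of $Q$ are $\nu$-null.

There are countably many such $Q$. By Proposition~\ref{prop: measures} and~\eqref{eq: null}, almost every ergodic component of $\mu$ is a multiple of $m$.
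\end{proof}

\section{Orbit Closures}\label{sec: closures}

The proof of Theorem~\ref{thm: closures} runs parallel to that of Proposition~\ref{prop: measures}. The following lemma takes the place of Claim 2.

\begin{lemma}\label{lem: spread}
Let $Z\subset X$ be closed and $\G$-invariant. Let $z\in X_W$ and let $R$ be a plane with $P_z\cap W\subset R\subset W$. Put $Q=R\vee P_z$ and $Y=H_Qz$. If $H_Rz\subset Z$, then $Y\cap X^\times\subset Z$.
\end{lemma}

\begin{proof}
Let $Q$ cross a wall $W'\neq W$. By Lemma~\ref{lem: sweep} and the countability of periodic planes, for almost every $h\in H_R$ with $hz\in X_{W'}$ we have
\[ \wh{hP_z\cap W'}\supset Q\cap W'. \]
For these $h$, \eqref{eq: one wall} gives $H_{Q\cap W'}hz\subset Z$. As $Z$ is closed, this holds for every $h\in H_R$ with $hz\in X_{W'}$. By Lemma~\ref{lem: angles}, these orbits exhaust $Y\cap X_{W'}$. Such a wall $W'$ exists by Lemma~\ref{lem: two}. Repeating the argument, starting from $W'$, gives $Y\cap X_W\subset Z$ as well.
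\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: closures}]
If $P\subset C$, take $Q=\wh P$ and apply Lemma~\ref{lem: hull}. So assume that $x=gH\in X^\times$, and put $Z=\overline{\G x}$.

Let $s$ be the largest dimension of $\wh{P_z\cap W}$, over all walls $W$ and all $z\in Z\cap X_W$. Call a leaf $Y$ over a crossing plane of dimension $s+1$ \emph{full} if $Y\cap X^\times\subset Z$. A full leaf exists, by~\eqref{eq: one wall} and Lemma~\ref{lem: spread}.

\subsubsection*{\textbf{Claim}} If $Y$ is a full leaf over $Q$, there is an open set $O\subset X^\times$ meeting $Y$ such that $Z\cap O\subset X^Q$.

Let $Q$ cross two walls $W_1,W_2$, with traces $R_1,R_2$. The open subset $Y\cap X_{W_1}\cap X_{W_2}$ of $Y$ is non-empty, by Lemma~\ref{lem: angles}. For almost every point $y$ of it, the traces $T_i=P_y\cap W_i$ satisfy $\wh T_i\supset R_i$. Fix such a $y$. The definition of $s$ forces $\wh T_i=R_i$.

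Suppose that $y_n\in Z$ converge to $y$ and $P_{y_n}\not\subset Q$. Along a subsequence, for a fixed $i$, the traces $P_{y_n}\cap W_i$ converge to $T_i$ without being contained in $R_i$. By Lemma~\ref{lem: drift}, some translates of these traces by elements $\g_j\in\G_{R_i}$ converge to a plane $T'\subset W_i$ with $\dim\wh{T'}>s$. The elements $\g_j$ preserve $a_{W_i}$. So the points $\g_jy_{n_j}$ accumulate at a point of $Z\cap X_{W_i}$ with trace $T'$. This contradicts the definition of $s$, and proves the claim.

Fix a full leaf $Y$, over a plane $Q$. The set $O$ contains a point of $\G x$. After translating $Y$, we may therefore assume that $P\subset Q$.

We show that $Q$ is closed. Suppose that distinct planes $\g_nQ$ converge to a crossing plane $Q_\infty$. The leaves over a given plane form a compact family, so along a subsequence the full leaves $\g_nY$ converge to a leaf $Y_\infty$ over $Q_\infty$. It is full, because $Z$ is closed and $X^\times$ is open. Let $O$ be given by the claim for $Y_\infty$. For large $n$, the set $\g_nY\cap O$ is a non-empty open subset of $\g_nY$ and is contained in $Z$. Its planes span $\g_nQ$ and lie in $Q_\infty$. So $\g_nQ=Q_\infty$ for all large $n$, which is absurd. By Proposition~\ref{prop: closed}, $Q$ is closed.

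Consequently $\G L_Qx$ is closed, and it contains $Z$. Almost every $y\in Y\cap X^\times$ has a plane lying in no other translate of $Q$. Such a $y$ belongs to $L_Qx$, so $\G_QY$ is a dense subset of $L_Qx$. It follows that $L_Qx\cap X^\times\subset Z$, and~\eqref{eq: null} gives
\[ Z\cap X^*=\G L_Qx\cap X^*. \]
Every point of $Q$ lies on a crossing $k$-plane contained in $Q$. Hence the image of $P$ in $M$ is dense in the image of $Q$, which is closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: angles}]
Let $\G$ be a torsion-free orientation-preserving subgroup of finite index in the geometrically finite group defining the packing. Take $d=n+1$ and $k=n$, and let $P$ be the hyperplane bounded by $S$. We may assume that $P$ is crossing. By Theorem~\ref{thm: closures}, either $\G P$ is dense among the crossing hyperplanes or $P$ is closed. In the first case the angles are dense. In the second case, \eqref{eq: thick} shows that every angle is realized by a translate of $P$ and a wall which both meet $K_1$. There are finitely many such pairs.
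\end{proof}

\end{document}
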